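\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\title[]{Reconstruction of rational maps from $2d-1$ multipliers}
\author{Claude}
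\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Gorbovickis, the multipliers of any $2d-2$ distinct periodic orbits, at most $d$ of them fixed points, determine a generic rational map of degree $d$ up to finitely many conjugacy classes. We show that one more multiplier gives uniqueness: the multipliers of any $2d-1$ distinct periodic orbits, of which at least one and at most $d$ are fixed points, determine a generic map up to conjugacy. For $d\ge3$ the number $2d-1$ cannot be lowered. We also show that, for each $m\ge5$, a generic map is determined by its multipliers of period $m$ alone. The proofs combine pinching, degenerations in which fixed points collide, and a local residue computation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Rat_d$ denote the variety of rational maps of the Riemann sphere of degree $d\ge2$. Its quotient $\cM_d=\Rat_d/\PSL_2(\bbC)$ by conjugation is an affine variety of dimension $2d-2$, defined over $\bbQ$ \cite{Si}. A periodic orbit $\cO$ of period $m$ has the multiplier $(f^m)'(z)$, $z\in\cO$, which is a conjugacy invariant. All periods in this paper are exact periods. We study how many multipliers are needed to recover a map, and which ones may be used.

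For $d=2$ the fixed point multipliers suffice \cite{Mi93}. In general, McMullen \cite{Mc} showed that the multipliers of all periodic orbits leave finitely many possibilities outside the flexible Latt\`es locus, and Ji and Xie \cite{JX} showed that they generically leave only one. Ji and Xie conjectured that periods $1$ and $2$ are enough. The cubic case is due to Gotou \cite{Got} and the polynomial analogue to Huguin \cite{Hu}. The conjecture was recently proved by Zhang \cite{Zh}, in every characteristic other than $2$. Zhang's reconstruction uses all $d+1+d(d-1)/2$ orbits of period at most $2$.

If finitely many possibilities are allowed, then the optimal statement is known. It was obtained by Gorbovickis, first under restrictions on the periods \cite{Go15} and then in general.

\begin{theorem}[\cite{Go26}]\label{thm_old}
Let $d\ge2$. Among $2d-2$ distinct periodic orbits, suppose that at most $d$ are fixed points. Then their multipliers are algebraically independent algebraic functions on $\Rat_d$.
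\end{theorem}

We show that a single additional multiplier removes the finite ambiguity left by Theorem~\ref{thm_old}.

\begin{definition}
The multipliers of $n$ distinct orbits of periods $m_1,\dots,m_n$ \emph{determine a generic map} if there is a nonempty Zariski open set $U\subset\cM_d$ with the following property. Whenever $[f]\in U$, the orbits $\cO_1,\dots,\cO_n$ of $f$ are distinct and have these periods, and $\tilde f\in\Rat_d$ has orbits with the same respective periods and multipliers, the map $\tilde f$ is conjugate to $f$.
\end{definition}

\begin{theorem}\label{thm_main}
For every $d\ge2$, the multipliers of any $2d-1$ distinct periodic orbits determine a generic map, provided that at least one and at most $d$ of these orbits are fixed points.
\end{theorem}

Equivalently, these multipliers map the moduli space of maps with $2d-1$ marked orbits birationally onto a hypersurface in $\bbC^{2d-1}$. For $d\ge3$ the theorem becomes false if $2d-1$ is replaced by $2d-2$, or if $d+1$ fixed points are allowed; see Remark~\ref{rem_sharp}. Over $\bbC$ it contains Zhang's theorem: $d$ fixed points and any $d-1$ of the orbits of period $2$ are already enough. Moreover, these $d-1$ orbits may be replaced by orbits of arbitrary periods greater than $1$.

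Our second result needs no fixed points.

\begin{theorem}\label{thm_single}
For every $d\ge2$ and $m\ge5$, the unordered collection of the multipliers of the orbits of period $m$ determines a generic map.
\end{theorem}

Together, the two theorems strengthen Theorem~\ref{thm_old} for every collection to which it applies.

\begin{corollary}\label{cor}
Fix $2d-2$ orbits as in Theorem~\ref{thm_old}, and add one more orbit $\cO$. The resulting $2d-1$ multipliers determine a generic map in each of the following cases:
\begin{enumerate}[(i)]
\item $\cO$ is a fixed point, and fewer than $d$ of the given orbits are fixed points;
\item $\cO$ is not a fixed point, and one of the given orbits is;
\item the period of $\cO$ is sufficiently large, in terms of $d$ and the given periods.
\end{enumerate}
\end{corollary}

We expect that the words ``at least one'' can be removed from Theorem~\ref{thm_main}, and that Theorem~\ref{thm_single} holds whenever there are at least $2d-1$ orbits of period $m$. We do not prove either statement. The obstacle to the first is described in Remark~\ref{rem_open}.

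The main new ingredient is a way to pass from one fixed point multiplier to all of them. When two fixed points collide, exchanging them defines a local involution, and this involution can be read off from the relation among the $2d-1$ multipliers. The pinching theorem of Cui and Tan \cite{CT} ensures that no competing map degenerates at the collision. The rest of the proof is an induction on the degree. It uses the one-hole degeneration and multiplier asymptotics introduced in \cite{Go26}, and a count of critical points in the spirit of Kiwi \cite{Ki}. The last part of the proof of Theorem~\ref{thm_single} builds on Zhang's method \cite{Zh}, as indicated in Section~\ref{sec_single}. The new difficulty there is that the fixed point multipliers are unknown.

\section{Strategy of the proof of Theorem~\ref{thm_main}}

\subsection{Marked periodic orbits and partners}

Put $N=2d-2$. Call $f\in\Rat_d$ \emph{very general} if $[f]$ lies on no proper subvariety of $\cM_d$ defined over $\bbQ$. We use two facts throughout.

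\begin{enumerate}[(I)]
\item The variety of maps with marked distinct orbits of prescribed periods is irreducible \cite[Section~2]{Go15}. Hence any two very general marked maps with the same periods differ by a field automorphism of $\bbC$ and a conjugacy.
\item By Theorem~\ref{thm_old}, the multipliers of at most $N$ distinct orbits of a very general map, at most $d$ of them fixed, are algebraically independent over $\bbQ$. In particular, distinct orbits have distinct multipliers, and any $N$ such multipliers are local coordinates on $\cM_d$. Conversely, a map with $N$ algebraically independent multipliers is very general.
\end{enumerate}

Let $f$ be very general, with marked orbits that include $N$ orbits as in Theorem~\ref{thm_old}. A \emph{partner} of $f$ is a conjugacy class of degree $d$ maps having orbits with the same periods and multipliers as the marked ones. Partners are very general and finite in number, and by (I) their number depends only on the periods. The maps for which uniqueness fails form a constructible set defined over $\bbQ$. It therefore suffices to show that \emph{one} very general marked map is its own only partner.

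In a one-parameter algebraic family, the partners are algebraic functions of the parameter, and so are given near any parameter value by convergent Puiseux series. Field automorphisms of $\bbC$ act on algebraic Puiseux series coefficientwise. For such series, $u\sim v$ means that $u/v\to1$, and $u\asymp v$ means that $u/v$ has a finite nonzero limit.

Suppose that $f$ has distinct fixed points $p_0,\dots,p_d$, with multipliers $\mu_i$ and indices $\iota_i=1/(1-\mu_i)$. Then $\sum\iota_i=1$, and partial fractions give the normal form (cf.\ \cite[Proposition~2.1]{Zh})
\begin{equation}\label{eq_nf}
f(z)=z-\frac1{h(z)},\qquad h(z)=\sum_{p_i\ne\infty}\frac{\iota_i}{z-p_i},\qquad f'(z)=1+h'(z)\,(z-f(z))^2 .
\end{equation}
Conversely, any $d+1$ distinct points and nonzero indices with sum $1$ define a map of degree $d$ in this way.

The proof of Theorem~\ref{thm_main} has two halves, proved in Sections~\ref{sec_pinch} and~\ref{sec_ind}.

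\begin{proposition}\label{prop_fixed}
Let $f$ be very general, with $2d-1$ marked orbits of which at least one and at most $d$ are fixed points. Then every partner of $f$ has the same $d+1$ fixed point multipliers as $f$.
\end{proposition}

\begin{proposition}\label{prop_ind}
Let $f$ be very general. Mark all its fixed points and any $d-1$ distinct orbits of periods at least $2$. Then $f$ is its own only partner.
\end{proposition}

\subsection{Proofs of the main theorem and of the corollary}

\begin{proof}[Proof of Theorem~\ref{thm_main}, assuming Propositions~\ref{prop_fixed} and~\ref{prop_ind}]
At least $d-1$ of the marked orbits are not fixed points. By Proposition~\ref{prop_fixed}, a partner remains a partner when all the fixed points are marked. Now apply Proposition~\ref{prop_ind}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, assuming Theorem~\ref{thm_single}]
Cases (i) and (ii) follow from Theorem~\ref{thm_main}. For (iii), let $\Delta$ be the degree of the map defined by the $N$ given multipliers. Suppose that $\cO$ has period $m\ge5$, and that the number $\nu$ of orbits of period $m$ outside the given collection exceeds $\Delta$.

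Let $\tilde f$ be a partner of $f$. Let $K$ and $\tilde K$ be the fields of moduli over $\overline\bbQ$ of $f$ and $\tilde f$, with the $N$ given orbits marked. Both have degree $\Delta$ over the field generated by the $N$ multipliers, so $[K\tilde K:K]\le\Delta$. Let $P\in K[T]$ and $\tilde P\in\tilde K[T]$ be the monic polynomials whose roots are the $\nu$ remaining multipliers of period $m$. By (I), the Galois group of $P$ over $K$ is $S_\nu$. A subgroup of $S_\nu$ of index less than $\nu$ is transitive, so $P$ is irreducible over $K\tilde K$. Since $P$ and $\tilde P$ have a common root, they are equal, and Theorem~\ref{thm_single} applies.
\end{proof}

\section{Pinching and the fixed point multipliers}\label{sec_pinch}

We use the following result of Cui and Tan \cite[Theorem~1.5]{CT}; see also \cite{HT} for the simple pinching needed here. A pinching path of a geometrically finite rational map converges uniformly to a rational map if it is supported on a non-separating annulus. This means an annulus in the space of grand orbits whose core curve lifts to arcs, and such that no finite union of closures of its lifts separates the Julia set.

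\begin{lemma}\label{lem_pinch}
Suppose that $f\in\Rat_d$ has $N$ distinct attracting orbits with nonzero multipliers, one of them a fixed point $p$ with multiplier $\lambda\in(0,1)$. Then there is a path of quasiconformal conjugates of $f$, starting at $f$ and converging in $\Rat_d$, along which this multiplier stays in $[\lambda,1)$ and tends to $1$, while the other $N-1$ multipliers stay constant.
\end{lemma}

\begin{proof}
Each attracting orbit attracts exactly one critical point, and that critical point has an infinite orbit. In particular $f$ is hyperbolic. In the linearizing coordinate at $p$, take a sector that projects to an annulus in the quotient torus whose closure avoids the critical orbit. The lift of this annulus adjacent to $p$ is an invariant band joining $p$ to a repelling fixed point. The closure of the band is a closed disk that contains no critical value of any iterate. Hence the closures of all lifts are pairwise disjoint closed disks, and the annulus is non-separating.

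Pinching widens the sector, so that the total angle $2\pi$ becomes some $\Theta\ge2\pi$ with $\Theta\to\infty$. The multiplier at $p$ becomes $\lambda^{2\pi/\Theta}$. The conjugacies are conformal on the other basins, so the other multipliers do not change.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_fixed}]
Let $\tilde f$ be a partner, and let $r\ge1$ be the number of fixed point multipliers common to $f$ and $\tilde f$. If $r\ge d$, the relation $\sum\iota_i=1$ finishes the proof. Suppose that $r\le d-1$. After changing the marking, we may assume that the marked orbits $\cO_0,\dots,\cO_N$ include all $r$ of these fixed points, that $\cO_0$ is a fixed point, and that $\cO_N$ is not. Denote the multipliers by $\lambda_0,\dots,\lambda_N$.

By (II), after applying an automorphism of $\bbC$, we may assume that $\lambda_1,\dots,\lambda_{N-1}$ have values $c_1,\dots,c_{N-1}$ in the unit disk $\bbD$. The marked pair $(f,\tilde f)$ is a generic point, over $\overline{\bbQ(c)}$, of an irreducible curve $Y$ of pairs with equal marked multipliers. On $Y$ we have $\lambda_i=c_i$ for $1\le i<N$, while $\lambda_0$ and $\lambda_N$ are nonconstant.

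Choose a point of the smooth compactification of $Y$ at which $\lambda_0=1$, and an arc ending there along which $\lambda_0$ runs through a short interval $[1-\eta,1)$. The marked classes with $\lambda_i=c_i$ for $1\le i<N$ form a curve on which $\lambda_0$ is a covering over this interval. By uniqueness of path lifting, each of the two maps follows the path of Lemma~\ref{lem_pinch}, up to conjugacy. Therefore both maps converge in $\cM_d$.

Let $f_*$ be one of the two limits. It has $N-1$ attracting orbits and a fixed point of multiplier $1$. Counting critical points, we see that this fixed point is exactly double and that there is no other parabolic orbit. Hence $\cO_1,\dots,\cO_N$ continue holomorphically near $f_*$.

The variety of maps with a marked, possibly multiple, fixed point is smooth, and $\lambda_0$ is a submersion on it. After marking $\cO_1,\dots,\cO_N$, the restriction of $(\lambda_1,\dots,\lambda_{N-1})$ to the hypersurface $\{\lambda_0=1\}$ is defined over $\bbQ$. Since the $c_i$ are algebraically independent, $c$ is a regular value of this restriction. Thus $(\lambda_0,\dots,\lambda_{N-1})$ is a submersion at $f_*$. Its fibers have dimension $3$, so they are locally the conjugacy classes.

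It follows that on the locus $\lambda_i=c_i$, $1\le i<N$, near $f_*$ we can write
\[
\lambda_N=\psi(\lambda_0),\qquad \lambda_*=\tau(\lambda_0).
\]
Here $\lambda_*$ is the multiplier of the second fixed point coming from the double point, and $\psi,\tau$ are holomorphic germs at $1$. Exchanging the two fixed points shows that $\tau\circ\tau=\mathrm{id}$ and $\psi\circ\tau=\psi$. Also $\tau\ne\mathrm{id}$, because the sum of the two indices stays bounded.

The germ $\psi$ is nonconstant. In a suitable coordinate $\zeta$ we have $\psi-\psi(1)=\zeta^k$, so its symmetries form a cyclic group, and $\tau$ is the only element of order two. The two limits give the same germ $\psi$, since $\lambda_N$ agrees along the arc. Hence they give the same $\tau$.

Near the end of the arc, the two maps therefore have the additional common fixed point multiplier $\tau(\lambda_0)$, which differs from $\lambda_0$ and from all the $c_i$. All but countably many points of the arc are Galois conjugate to $(f,\tilde f)$. This contradicts the definition of $r$.
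\end{proof}

\begin{remark}\label{rem_open}
When the multiplier of an orbit of period $m>1$ tends to $1$, the orbit may either collide with another orbit of period $m$ or collapse onto a shorter orbit. Only the first behavior gives an involution. We have not been able to exclude that $f$ behaves in one way and its partner in the other. This is why Theorem~\ref{thm_main} requires a fixed point.
\end{remark}

\section{Colliding fixed points and a simple hole}\label{sec_ind}

We prove Proposition~\ref{prop_ind} by induction on $d$. For $d=2$ it follows from \eqref{eq_nf}, since three points can be normalized. Let $d\ge3$, assume the proposition in degree $d-1$, and let $m_1,\dots,m_{d-1}\ge2$ be the given periods. Write $m=m_{d-1}$.

A very general map of degree $d-1$ has at least $d-2$ orbits of each period greater than $1$. Let $g$ be such a map, with fixed points $q_0,\dots,q_{d-1}$, indices $\kappa_0,\dots,\kappa_{d-1}$, and distinct orbits $\cO_1,\dots,\cO_{d-2}$ of periods $m_1,\dots,m_{d-2}$. Denote the multipliers of these orbits by $\ell_1,\dots,\ell_{d-2}$.

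\subsection{Recognizing a collision}

\begin{lemma}\label{lem_collision}
Let $\iota_0,\dots,\iota_d$ satisfy $\iota_j+\iota_d=\kappa_j$ for some $j<d$, and $\iota_i=\kappa_i$ for $i\ne j,d$. Assume that $\iota_d$ is transcendental over the field generated by the multipliers of $g$. Let $F_s$ be an algebraic family of degree $d$ maps whose fixed points $p_i(s)$ have the constant indices $\iota_i$. Suppose that, as $s\to0$, the class $[F_s]$ diverges in $\cM_d$, and that $F_s$ has orbits of periods $m_1,\dots,m_{d-2}$ whose multipliers tend to $\ell_1,\dots,\ell_{d-2}$.

Then, after a conjugacy depending on $s$, we have $p_i\to q_i$ for $i<d$ and $p_d\to q_j$, and the given orbits tend to $\cO_1,\dots,\cO_{d-2}$.
\end{lemma}

\begin{proof}
By (II) in degree $d-1$, the numbers $\ell_1,\dots,\ell_{d-2}$ are algebraically independent over $\bbQ$, and any $d-3$ of them are algebraically independent over $\bbQ(\iota)$.

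\emph{The limiting maps.} The configuration $(p_i(s))$ converges to a stable tree of spheres with $v\ge2$ vertices. For each vertex $x$ there is a coordinate, depending on $s$, in which the $p_i$ have $e_x+1\ge3$ distinct finite limits. Call such a limit a \emph{node} if several $p_i$ tend to it. The edges of the tree pair off the nodes, and $\sum_x(e_x-1)=d-1$.

No proper nonempty partial sum of the $\iota_i$ is algebraic. So by \eqref{eq_nf}, in the coordinate of $x$, the maps $F_s$ converge away from the nodes to a map $G_x$ of degree $e_x$. Its fixed points are the $e_x+1$ limits, and their indices are the corresponding partial sums. Paired nodes have indices with sum $1$, and therefore reciprocal nonzero multipliers.

The maps $G_x$ have $\sum(2e_x-2)=N$ critical points in total, none of them at a node. Hence every critical point of $F_s$ converges, for exactly one $x$, to a critical point of $G_x$. Let $\rho$ be the number of these critical points, counted with multiplicity, whose $G_x$-orbit contains a node.

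Call a given orbit \emph{inner} if, for some $x$, none of its points tends to a node. It then converges to an orbit of $G_x$. This limit has multiplier $\ell_i\ne1$, and so has the same period. Let $n$ be the number of inner orbits and $n'=d-2-n$. The numbers $v,\rho,n,n'$ do not change when we apply an automorphism of $\bbC$.

\emph{We claim that $n'\le\rho$.} Apply an automorphism that moves all the $\ell_i$ into $\bbD$. Consider a given orbit, of period $k$ and multiplier $\lambda_s$. The Koenigs linearization \cite[Section~8]{Mi06} gives a holomorphic map $\phi_s$ from $\bbD$ to its basin and a critical point $c_s$ of $F_s$ in this basin, such that $\phi_s(0)$ lies on the orbit and $\phi_s(\lambda_s)=F_s^k(c_s)$.

Along a subsequence, $c_s$ tends to a critical point $\bar c$ of some $G_x$. Suppose that the orbit of $\bar c$ contains no node. For $0\le i<k$ the maps $F_s^i\circ\phi_s$ omit all fixed points of $F_s$, so they form a normal family in the coordinate of $x$. Every limit map takes the value $G_x^{k+i}(\bar c)$, which is not a node. By Hurwitz's theorem it omits the nodes. Evaluating at $0$ shows that the orbit is inner. Thus the basin of each non-inner orbit contains one of the $\rho$ critical points, which proves the claim.

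\emph{All given orbits are inner.} Otherwise $n\le d-3$, and another automorphism makes $d$ of the fixed points and all $n$ inner limit orbits attracting, with no node indifferent. Each edge then contributes one more attracting fixed point. All these multipliers are nonzero, so each of these orbits attracts a critical point with infinite orbit. Hence
\[
d+n+(v-1)+\rho\le 2d-2 .
\]
Since $n+\rho\ge d-2$ and $v\ge2$, this is impossible.

\emph{They all lie on one sphere.} The map $G_x$ is determined by its indices and $e_x-2$ cross-ratios. If the orbits were spread over several vertices, the multipliers on each vertex would be algebraically independent over $\bbQ(\iota)$. This would give $d-2\le\sum(e_x-2)=d-1-v$, which is false. So they lie on one vertex $x$, and $d-3\le e_x-2$. It follows that $e_x=d-1$ and $v=2$, and that exactly one pair $\{p_i:i\in I\}$ collides on the sphere $x$.

\emph{The pair is $I=\{j,d\}$.} Let $\Sigma$ be the Zariski closure of the set of all vectors $(\kappa,\ell)$ arising from marked maps of degree $d-1$. By (I) and (II), it is an irreducible hypersurface in $\{\sum\kappa_i=1\}\times\bbC^{d-2}$, defined over $\bbQ$ and symmetric in the $\kappa_i$. Let $\Sigma_I$ be its preimage under the linear map that replaces the two indices labelled by $I$ with their sum.

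The point $(\iota,\ell)$ has transcendence degree $2d-3$ and lies on both $\Sigma_I$ and $\Sigma_{\{j,d\}}$, so these hypersurfaces coincide. If $I\ne\{j,d\}$, then $\Sigma$ is invariant under adding a constant to one $\kappa_i$ and subtracting it from another. By symmetry its equation does not involve $\kappa$ at all. This contradicts the algebraic independence of the $\ell_i$.

Therefore $G_x$ is a partner of $g$. By the induction hypothesis it is conjugate to $g$, and the conjugacy matches fixed points and orbits with equal multipliers.
\end{proof}

\subsection{Multiplier asymptotics near a hole}

Choose the coordinate so that $\infty$ is not preperiodic for $g$. No critical point of $g$ is preperiodic, since $g$ is very general. Let $K$ be the algebraic closure of the field generated by the coefficients of $g$. Consider the maps \eqref{eq_nf} with
\[
h(z)=\sum_{i=0}^{d-1}\frac{\kappa_i}{z-p_i}+\eps\left(\frac1{z-a}-\frac1{z-q_0}\right),
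\qquad p_i=q_i\ \text{ for } i\le2 .
\]
Let $a$ range over a compact set disjoint from $\cO_1,\dots,\cO_{d-2}$, and let $\eps$ be small. These orbits persist, with multipliers $\lambda_1,\dots,\lambda_{d-2}$. By (II) and the implicit function theorem, there are unique $p_3,\dots,p_{d-1}$ near $q_3,\dots,q_{d-1}$ such that $\lambda_i=\ell_i$ for $i\le d-3$. Denote the resulting map by $f_{a,\eps}$, and write
\[
\lambda_{d-2}=\ell_{d-2}+\eps\,\chi_\eps(a).
\]

The function $\chi_\eps(a)$ is holomorphic in $(a,\eps)$, and $\chi_0$ is a nonconstant rational function over $K$. Indeed, with the $p_i$ held fixed, the derivative of the map in $\eps$ at $\eps=0$ is $(z-g(z))^2\big(\frac1{z-a}-\frac1{z-q_0}\big)$. The variation of a multiplier is a linear combination of the values of this function and of its $z$-derivative along the orbit, and the derivative enters with nonzero coefficients. As a function of $a$, it thus has double poles on the orbit and no other poles. Finally, $\chi_0$ is the variation of $\lambda_{d-2}$ plus a constant linear combination of the variations of $\lambda_1,\dots,\lambda_{d-3}$. So $\chi_0$ has double poles on $\cO_{d-2}$.

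In particular, $f_{a,\eps}$ is very general whenever $a$ and $\eps$ are algebraically independent over $K$.

\begin{remark}\label{rem_sharp}
Since $\deg\chi_0\ge2$, for small $\eps$ a generic $a$ admits some $\tilde a\ne a$ with $\chi_\eps(\tilde a)=\chi_\eps(a)$. The maps $f_{a,\eps}$ and $f_{\tilde a,\eps}$ are not conjugate. Hence, for $d\ge3$, the $d+1$ fixed points together with $d-2$ other orbits never determine a generic map. This proves both sharpness claims made after Theorem~\ref{thm_main}.
\end{remark}

The last marked orbit will pass once through the hole $a$. We parametrize the hole by $a=g^{m-1}(c)$ and set
\[
C(c)=-(g^{m-1})'(c)\left(\frac{c-g(a)}{a-g(a)}\right)^2 .
\]
Parts (i) and (ii) of the next lemma adapt the computations of \cite[Section~3]{Go26} to period $m$.

\begin{lemma}\label{lem_hole}
\begin{enumerate}[(i)]
\item Let $c$ be transcendental over $K$. Then $f_{a,\eps}$ has a unique orbit $\cO(c,\eps)$ of period $m$ that tends to $(a,c,g(c),\dots,g^{m-2}(c))$ as $\eps\to0$. If $\lambda$ is its multiplier, then $\eps\lambda$ is holomorphic near $(c,0)$ and equals $C$ for $\eps=0$.
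\item If $a(\eps)$ has a limit transcendental over $K$, then every orbit of period $m$ of $f_{a(\eps),\eps}$ with multiplier $\asymp1/\eps$ is of this form.
\item Let $j\le2$, and suppose that $g^{m-1}(c_0)=q_j\ne g^{m-2}(c_0)$. Then $\cO(c,\eps)$ extends to a neighborhood of $(c_0,0)$, and $\eps(a-q_j)^2\lambda$ is holomorphic and nonzero there.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h_1+\eps/(z-a)$, so that $h_1\to1/(z-g(z))$ as $\eps\to0$.

For (i), put $z_0=a+\eps\zeta$, and let $z_1$ be the preimage of $z_0$ under $f_{a,\eps}^{m-1}$ along the inverse branch through $c$. The orbit closes up if and only if $1/\zeta+h_1(z_0)=1/(z_0-z_1)$. At $\eps=0$ this equation has a unique solution $\zeta$, which is finite, nonzero and simple, so the implicit function theorem applies. For $y=f_{a,\eps}(z)$, formula \eqref{eq_nf} gives
\[
\eps f_{a,\eps}'(z)=\eps\big(1+h_1'(z)(z-y)^2\big)-\big(1-h_1(z)(z-y)\big)^2 .
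\]
If $z\to a$ and $y\to\bar y$, the right side tends to $-\big((\bar y-g(a))/(a-g(a))\big)^2$. This proves (i).

In (ii), the limit of $a(\eps)$ is neither periodic nor postcritical for $g$. Between visits to it, the limiting orbit follows $g$. So the last formula shows that an orbit with $k\ge1$ visits has multiplier $\asymp\eps^{-k}$. An orbit with no visit has bounded multiplier. Hence $k=1$.

For (iii), put $t=a-q_j$ and $z_0=a+\eps t\zeta$, and let $\iota$ be the index of $q_j$ for $f_{a,\eps}$. The point $z_1$ depends holomorphically on the parameters, since $c_0,\dots,g^{m-2}(c_0)$ avoid $q_j$. Multiplied by $t$, the closing equation reads
\[
\frac1\zeta+\frac{\iota}{1+\eps\zeta}=O(t),
\]
with holomorphic right side. It has the simple solution $\zeta=-1/\kappa_j$ at $t=\eps=0$. There $\eps t^2h'(z_0)$ is holomorphic with value $-\kappa_j^2$, and \eqref{eq_nf} gives the assertion.
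\end{proof}

For $c\in g^{-(m-1)}(q_j)$ put $\Gamma(c)=(g^{m-1})'(c)(c-q_j)^2$. As $c$ tends to a point $c_0\ne q_j$ of this set,
\begin{equation}\label{eq_pole}
C(c)\sim-\frac{\kappa_j^2\,\Gamma(c_0)}{(a-q_j)^2}.
\end{equation}
At $c=q_j$ the function $C$ is finite.

\begin{lemma}\label{lem_good}
For each $j$ there is a point $c_0$ with $g^{m-1}(c_0)=q_j\ne g^{m-2}(c_0)$ such that $\Gamma(c)/\Gamma(c_0)$ is not a root of unity for any other $c\in g^{-(m-1)}(q_j)$.
\end{lemma}

\begin{proof}
Move $q_j$ to infinity by $\zeta=1/(z-q_j)$. The numbers $-1/\Gamma(c)$, $c\ne q_j$, become the residues of $g^{m-1}$ at its finite poles. The assertion is invariant under automorphisms of $\bbC$. By (I), it suffices to find one map of degree $d-1$ fixing $\infty$ for which all poles of the $(m-1)$st iterate are simple, and exactly one residue has maximal modulus, at a pole that reaches $\infty$ only at the last step. These conditions persist under perturbation.

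Take
\[
G(\zeta)=\frac\zeta2+\beta\sum_{i=1}^{d-2}\frac{b_i}{\zeta-e_i},
\]
with $b_1=2$, all other $b_i=1$, and distinct $e_i$ such that $2^ke_i\ne e_l$ for all $k\ge1$ and all $i,l$. A finite pole of $G^{m-1}$ satisfies $G^k(\zeta)=e_i$ with $0\le k\le m-2$, and its residue is $2^{k-m+2}\beta b_i/(G^k)'(\zeta)$. As $\beta\to0$, along the backward orbits of the $e_i$, one inverse branch tends to $\zeta\mapsto2\zeta$, and $G'$ tends to infinity on all other branches. So the residue is $\sim2^{2k-m+2}\beta b_i$ if only the first branch is used, and $o(\beta)$ otherwise. The unique maximum occurs for $k=m-2$ and $i=1$.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Proposition~\ref{prop_ind}]
Mark on $f_{a,\eps}$ the fixed points, the continuations of $\cO_1,\dots,\cO_{d-2}$, and $\cO(c,\eps)$. Let $\delta$ be the number of partners. Fix $j\in\{0,1,2\}$ and take $c_0$ from Lemma~\ref{lem_good}.

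Choose a small closed disk $V$ around $q_j$ on which $\chi_0$ takes the value $\chi_0(q_j)$ only at $q_j$. Then choose a smaller disk $V'$ around $q_j$ such that $\chi_\eps(V')\cap\chi_\eps(\partial V)=\emptyset$ for all small $\eps$.

First fix a small $\eps$, transcendental over $K$, and let $c\to c_0$. The limiting map $f_{q_j,\eps}$ has degree $d-1$. It is very general, because $d-1$ of its indices, the numbers $\ell_1,\dots,\ell_{d-3}$, and $\eps$ are algebraically independent. By Lemma~\ref{lem_hole}(iii) the last marked multiplier tends to infinity, so every partner diverges in $\cM_d$. Apply Lemma~\ref{lem_collision} with $f_{q_j,\eps}$ in place of $g$, and normalize three fixed points of the partner to be $q_0,q_1,q_2$. By the uniqueness in the definition of $f_{a,\eps}$, every partner has the form
\begin{equation}\label{eq_partner}
f_{\tilde a,\eps},\qquad \tilde a\in V,\qquad \chi_\eps(\tilde a)=\chi_\eps(a).
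\end{equation}
As $a$ moves in $V'$, the point $\tilde a$ cannot reach $\partial V$. By analytic continuation, \eqref{eq_partner} therefore describes all partners for $c$ in a neighborhood of $c_0$ that does not depend on $\eps$.

Now fix $c$ in this neighborhood, transcendental over $K$, and let $\eps\to0$. For each partner, $\tilde a$ tends to a point $\tilde a_0\in V$ with $\chi_0(\tilde a_0)=\chi_0(a)$, so $\tilde a_0$ is transcendental over $K$. By Lemma~\ref{lem_hole}(ii), the last marked orbit of the partner is $\cO(\tilde c(\eps),\eps)$, where $\tilde c(\eps)$ tends to a point $\tilde c$ with
\[
g^{m-1}(\tilde c)=\tilde a_0,\qquad C(\tilde c)=C(c).
\]
Since $C'(\tilde c)\ne0$, the limit $\tilde c$ and the value of the last multiplier determine the partner. So we obtain $\delta$ distinct points $\tilde c$, one of which is $c$.

This construction commutes with automorphisms of $\bbC$ over $K$, and these act transitively on the transcendental values of $c$. Hence the points $\tilde c$ are the roots of one polynomial of degree $\delta$ with coefficients in $K(c)$, the same for $j=0,1,2$.

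Finally let $c\to c_0$. The relation $\chi_0(\tilde a_0)=\chi_0(a)$ in $V$ gives $\tilde a_0-q_j\sim\omega(a-q_j)$ for a root of unity $\omega$. So $\tilde c$ tends to a point $\tilde c_0\in g^{-(m-1)}(q_j)$, and \eqref{eq_pole} yields $\Gamma(\tilde c_0)=\omega^2\Gamma(c_0)$. By Lemma~\ref{lem_good}, $\tilde c_0=c_0$. As $C$ has a double pole at $c_0$, it follows that $\delta\le2$.

If $\delta=2$, the second root is a rational function $T(c)\ne c$ with $C\circ T=C$. Then $T$ is a M\"obius transformation. It fixes the three distinct points $c_0$ belonging to $j=0,1,2$, which is a contradiction. Hence $\delta=1$.
\end{proof}

\section{The multipliers of a single period}\label{sec_single}

In this section $m\ge5$, and we prove Theorem~\ref{thm_single}. We use a family in which all multipliers of period $m$ are asymptotically equal. A residue computation shows that every partner degenerates in the same way, and the next term of the expansion then identifies the partner.

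\subsection{The test family}

A \emph{necklace} is a cyclic word $w=(w_j)_{j\in\bbZ/m}$ in the letters $1,\dots,d$ that is not a power of a shorter word. For two-cycles, the following expansion is due to Zhang \cite[Proposition~2.3]{Zh}.

\begin{lemma}\label{lem_expansion}
Consider a family \eqref{eq_nf} depending on $t\to0$, with $p_0=\infty$, with $p_1,\dots,p_d$ bounded, and with $\iota_1,\dots,\iota_d\asymp t$. Suppose that $\varrho=\max_{i\ne l}|t|/|p_i-p_l|$ tends to $0$. Then the orbits of period $m$ correspond bijectively to the necklaces, and their multipliers are
\[
\lambda_w=\prod_j\mu_{w_j}\cdot\Big(1+2\sum_j\eta_{w_j}(p_{w_{j+1}}-p_{w_j})+O(\varrho^2)\Big),
\qquad \eta_i=\sum_{l\ne i}\frac{\iota_l}{p_i-p_l}.
\]
\end{lemma}

\begin{proof}
Write $h=\iota_i/(z-p_i)+\eta_i(z)$ and $z=p_i+\iota_i\zeta$. For bounded $\zeta$ we have $\eta_i(z)=\eta_i+O(\varrho^2)=O(\varrho)$ and $\iota_i\eta_i'(z)=O(\varrho^2)$. The equation $f(z)=y$ becomes $z-y=\zeta\big(1-\eta_i(z)(z-y)\big)$. It defines $d$ contracting inverse branches with disjoint images on a fixed large disk, and these give the coding. By \eqref{eq_nf},
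\[
-\iota_if'(z)=-\iota_i+\big(1-\eta_i(z)(z-y)\big)^2-\iota_i\eta_i'(z)(z-y)^2 .
\]
Since $-\iota_i\mu_i=1-\iota_i$, we get $f'(z)=\mu_i\big(1+2\eta_i(y-p_i)+O(\varrho^2)\big)$. Multiply along the orbit.
\end{proof}

Fix algebraically independent numbers $\gamma_1,\dots,\gamma_d,p_3,\dots,p_d$, and set $p_0=\infty$, $p_1=0$, $p_2=1$. Let $f_t$ be the map with these fixed points and with $\mu_i=t^{-1}+\gamma_i$ for $i\ge1$. Mark all its orbits of period $m$. By Lemma~\ref{lem_expansion},
\begin{equation}\label{eq_first}
\lambda_w=t^{-m}\big(1+t\ell_w+O(t^2)\big),\qquad \ell_w=\sum_j\gamma_{w_j}+\Theta_w(p),
\end{equation}
where
\[
\Theta_w(p)=2\sum_j\xi_{w_j}(p)\,(p_{w_j}-p_{w_{j+1}}),\qquad \xi_i(p)=\sum_{l\ne i}\frac1{p_i-p_l}.
\]
Let $F$ be a partner of $f_t$, meromorphic in a root $s$ of $t$. All its multipliers of period $m$ equal $t^{-m}(1+O(t))$.

\subsection{Local sums of indices}

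In this subsection $h,p_i,\iota_i$ refer to $F$. We allow coordinates that depend on $s$, and pass to roots of $s$ when needed.

Suppose that, in some coordinate, $h$ converges off a finite set to a rational function $\bar h$. Put $G=z-1/\bar h$, with $G\equiv\infty$ if $\bar h=0$. Let $a\in\bbC$ be a point where $\bar h$ is finite. Let $n_a$ be the number of fixed points tending to $a$, let $\sigma_a$ be the sum of their indices, and let $H_a$ be the monic polynomial having them as roots. If $n_a\ge1$, the polar part of $h$ near $a$ tends to zero by Cauchy's formula. So we can write
\[
h=u_a+\eps_aP_a/H_a ,
\]
where $u_a$ is holomorphic in $(s,z)$ near $(0,a)$, $\eps_a$ is a positive power of $s$, and $P_a$ is a polynomial in $z$ of degree less than $n_a$ with a nonzero limit at $s=0$.

Let $\bfa=(a_j)_{j\in\bbZ/m}$ be a sequence of such points $a$ that is invariant under no nontrivial shift. Let $J=\{j:a_{j+1}\ne G(a_j)\}$ be its set of \emph{jumps}, and assume that $n_{a_j}\ge1$ for all $j\in J$.

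\begin{lemma}\label{lem_key}
Suppose that either \textup{(a)} $\bar h=0$, or \textup{(b)} $\deg G=1$ and $J\ne\emptyset$, or \textup{(c)} $\deg G\ge2$ and $J=\emptyset$. Then $\prod_{j\in J}\eps_{a_j}\asymp t^m$. In case \textup{(a)}, moreover, $\prod_j(\sigma_{a_j}/n_{a_j})\sim\pm t^m$, with a sign that depends only on $m$.
\end{lemma}

\begin{proof}
We abbreviate the subscript $a_j$ to $j$. Near $\bfa$, the periodic orbits of $F$ are the common zeros of the holomorphic functions
\[
E_j=H_j(z_j)\big(1+(z_{j+1}-z_j)h(z_j)\big)=(H_jh)(z_j)\,\big(z_{j+1}-F(z_j)\big).
\]
At $s=0$, up to a unit, $E_j$ equals $(z_j-a_j)^{n_j}$ if $j\in J$, and $(z_j-a_j)^{n_j}(z_{j+1}-G(z_j))$ otherwise. The common zero $\bfa$ is isolated. Indeed, if some $z_j=a_j$, we can solve backwards for all the other variables. If not, then $J=\emptyset$ and $z_0$ is a fixed point of $G^m$.

So for small $s\ne0$ there are $n\ge1$ zeros near $\bfa$. They have exact period $m$, by the assumption on $\bfa$. At a zero with multiplier $\lambda$, the Jacobian of $(E_j)$ is $\pm(1-\lambda)\prod_j(H_jh)(z_j)$. For $j\in J$, the equation $E_j=0$ gives
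\[
(H_jh)(z_j)=\frac{\eps_jP_j(z_j)}{1+(z_{j+1}-z_j)u_j(z_j)} .
\]
We now use continuity and the transformation law for the Grothendieck residue \cite[Section~5.1]{GH}. For every holomorphic germ $\phi$ at $\bfa$, summing over the $n$ zeros gives
\begin{equation}\label{eq_res}
\sum\frac{\phi}{1-\lambda}=\pm\prod_{j\in J}\eps_j\cdot\big(L(\phi)+o(1)\big),
\end{equation}
where
\[
L(\phi)=\Res_{\bfa}\frac{\phi\,U\prod_{j\in J}P_j(z_j)|_{s=0}\;dz_0\wedge\dots\wedge dz_{m-1}}{\prod_{j\in J}(z_j-a_j)^{n_j}\prod_{j\notin J}(z_{j+1}-G(z_j))}.
\]
Here $U$ is a unit, and $U=1$ in case (a).

The functional $L$ is nonzero. In case (c) this follows from local duality. In cases (a) and (b) we eliminate the variables $z_j$ with $j\notin J$, and use that $P_j|_{s=0}$ is nonzero of degree less than $n_j$.

On the other hand, every $\lambda$ satisfies $\lambda\sim t^{-m}$, so the left side of \eqref{eq_res} is $-t^m(n\phi(\bfa)+o(1))$. Comparing the two expressions proves the first assertion, and shows that $L(1)\ne0$. In case (a) we have $n=\prod n_j$ and $L(1)\prod\eps_j\sim\prod\sigma_j$, which gives the second assertion.
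\end{proof}

\begin{lemma}\label{lem_indices}
One index of $F$ tends to $1$, and all the others tend to $0$.
\end{lemma}

\begin{proof}
We first exclude two kinds of limits $G$.

Suppose that $\deg G\ge2$ in some coordinate. By Baker's theorem \cite{Ba}, a rational map of degree at least $2$ has an orbit of every exact period $m\ge4$. Move $\infty$ off such an orbit of $G$. Then Lemma~\ref{lem_key}(c) gives $1\asymp t^m$, which is absurd.

Suppose that $\deg G=1$ and that some fixed point of $F$ tends to a point $a\ne G(a)$. We may assume that $G(\infty)=\infty$. For $2\le k\le m-1$, let $\bfa$ consist of $k$ copies of $a$ followed by $G^{-(m-k)}(a),\dots,G^{-1}(a)$. Its jumps are the first $k-1$ or the first $k$ positions, so $\bfa$ has no shift symmetry. By Lemma~\ref{lem_key}(b), $\eps_a^{|J|}\asymp t^m$. But $|J|\le2$ for $k=2$, whereas $|J|\ge3$ for $k=m-1$. This is a contradiction.

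Now suppose that some index is unbounded. Put that fixed point at $\infty$, and put another preimage of it at $0$, so that $h(0)=0$. The order in $s$ of $s^rh(s^rz)$ is a continuous piecewise affine function of $r$. It is negative for $r\ll0$, because $\sum_{p_i\ne\infty}\iota_i$ is unbounded, and it is positive for $r\gg0$. Rescale by $s^r$, where $r$ is its smallest zero.

The limit $\bar h$ is then nonzero. If $\bar h\asymp z^k$ at infinity, the slope just to the left of $r$ is $k+1$, so $k\ge0$. Hence $G=z+O(1)$ at infinity. Thus either $\deg G\ge2$, or $\bar h$ is a nonzero constant and $G$ is a translation. In the second case, $h(0)=0$ forces a pole of $h$ to tend to $0$. Both possibilities have been excluded.

So all indices are bounded. Suppose that one of them has a limit other than $0$ and $1$. Put that fixed point at $0$, another one at $\infty$, and the nearest of the remaining ones at $1$. Then $h$ converges, and $G$ has a simple fixed point at $0$ with nonzero multiplier. If $\deg G=1$, then $G$ cannot fix both $1$ and $\infty$. So we again reach an excluded case.

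Hence all limits are $0$ or $1$, and their sum is $1$.
\end{proof}

Put the fixed point whose index tends to $1$ at $p_0=\infty$. Normalize $p_1,\dots,p_d$ to be bounded and not all to have the same limit.

\begin{lemma}\label{lem_separated}
We have $\iota_1\sim\dots\sim\iota_d\asymp t$, and the points $p_1,\dots,p_d$ have distinct limits.
\end{lemma}

\begin{proof}
\emph{The indices.} Take any affine coordinate in which two of the $p_i$ have distinct finite limits. Then $\bar h=0$. For two such limits $a\ne b$, apply Lemma~\ref{lem_key}(a) to $(a,b,\dots,b)$ and to $(a,a,b,\dots,b)$. We obtain $\sigma_a/n_a\sim\sigma_b/n_b\asymp t$. Thus every cluster of fixed points has asymptotically the same mean index as each of its maximal subclusters. Descending to single points, we find that all $\iota_i\sim\iota$ for some $\iota\asymp t$.

\emph{No two points are at distance $O(t)$.} Suppose that $n\ge2$ of the points, including $p_1$, lie within $O(t)$ of $p_1$. Let $\Pi$ be the monic polynomial of degree $n$ whose roots are the corresponding limits of $(p_i-p_1)/\iota$. Let $a=\lim p_1$, let $b\ne a$ be another limit, and put $c=b-a$.

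Repeat the computation of Lemma~\ref{lem_key} with $z_0=p_1+\iota\zeta$ and with $z_1,\dots,z_{m-1}$ near $b$. Since $h(z_0)\to\Pi'(\zeta)/\Pi(\zeta)$, the equation $E_0$ is replaced in the limit by $\Pi+c\Pi'=0$. The other equations are unchanged. For the solutions near a root $\zeta_0$ of $\Pi+c\Pi'$, formula \eqref{eq_res} becomes
\[
\sum\frac{\phi(\zeta)}{1-\lambda}=\pm\iota\,\sigma_b^{m-1}\Big(\Res_{\zeta_0}\frac{\phi\,\Pi'\,d\zeta}{\Pi+c\Pi'}+o(1)\Big).
\]
Counting the solutions and using $\lambda\sim t^{-m}$, we see that the same sum equals
\[
-t^mn_b^{m-1}\Big(\Res_{\zeta_0}\frac{\phi\,(\Pi'+c\Pi'')\,d\zeta}{\Pi+c\Pi'}+o(1)\Big).
\]
This holds for all $\zeta_0$ and all $\phi$. So there is a constant $\kappa$ such that $\Pi+c\Pi'$ divides $\kappa\Pi'-\Pi'-c\Pi''$. Comparing degrees gives $\kappa=1$ and $\Pi''=0$, which contradicts $n\ge2$.

\emph{The limits are distinct.} Lemma~\ref{lem_expansion} now applies to $F$. Suppose that the smallest distance $r$ between the $p_i$ tends to $0$, so that $t=o(\varrho)$. The necklaces $i^{m-3}l\,i\,l$ and $i^{m-2}l^2$ have multipliers with ratio $1+O(t)$. Hence $(\eta_i-\eta_l)(p_i-p_l)=o(\varrho)$. This gives $\eta_i-\eta_l=o(\varrho)$ whenever $p_i$ and $p_l$ have different limits, and therefore for all $i,l$.

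As in \cite[Section~3]{Zh}, consider a smallest cluster. Let $p_k$ belong to a closest pair, and let $B$ be the set of $i$ with $p_i-p_k=O(r)$. For $i\in B$ we have $\eta_i=\iota\sum_{l\in B\setminus\{i\}}(p_i-p_l)^{-1}+o(\varrho)$. Consequently
\[
\sum_{i\in B}\eta_i=o(\varrho),\qquad \sum_{i\in B}\eta_i(p_i-p_k)=\binom{|B|}2\iota+o(t).
\]
The first relation shows that every $\eta_i$ is $o(\varrho)$. Then the second sum is $o(t)$, a contradiction.
\end{proof}

\subsection{Identifying the partner}

For a configuration $p$ of $d$ distinct points of $\bbC$, put
\[
\theta_{il}(p)=2(\xi_i(p)-\xi_l(p))(p_i-p_l).
\]
These numbers are invariant under affine changes of $p$. From $\sum\xi_i=0$ and $\sum\xi_ip_i=\binom d2$ we get $\sum_{i<l}\theta_{il}=d^2(d-1)$. Up to a constant factor, the $\theta_{il}$ are Zhang's pair invariants with equal weights. The factorization argument in part (i) below comes from \cite[Section~3]{Zh}, where the weights are generic.

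\begin{lemma}\label{lem_theta}
\begin{enumerate}[(i)]
\item A generic configuration $p$ is determined up to affine maps by $\theta(p)$.
\item The Zariski closure $Y$ of the image of $\theta$ is not invariant under translation along any line.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=2$ there is only one configuration, so assume $d\ge3$. Regard $p$ and $\xi(p)$ as linear forms on $\{x\in\bbC^d:\sum x_i=0\}$. The numbers $\theta_{il}$ are the values of the quadratic form $2\,\xi(p)\,p$ at the vectors $e_i-e_l$, and they determine this form.

(i) If $\theta(\tilde p)=\theta(p)$, unique factorization leaves two possibilities. Either $\tilde p$ is affinely equivalent to $p$, or we may assume that $\tilde p=\xi(p)$ and that $\xi(\tilde p)$ is proportional to $p$ as a linear form. In the second case, normalize $\sum p_i=0$. The identity $\sum\xi_i(\tilde p)\tilde p_i^2=(d-1)\sum\tilde p_i$ then gives $\sum p_i\xi_i(p)^2=0$. This fails generically, since the sum has a double pole along $p_1=p_2$.

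(ii) By (i), $Y$ has dimension $d-2$, and so does its asymptotic cone. Letting $p_i-p_l\to0$, we see that this cone contains the linear space $W_{il}=\{(x_i-x_l)\,p:p_i=p_l\}$. This space has dimension $d-2$, so it is a component of the cone. If $Y$ is invariant along the line spanned by a quadratic form $\mathbf v$, then so is each component of the cone. Hence $\mathbf v\in W_{il}$ for all $i\ne l$. Then $\mathbf v$ has three pairwise nonproportional linear factors, so $\mathbf v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_single}]
By Lemmas~\ref{lem_expansion} and~\ref{lem_separated}, the fixed point multipliers $\tilde\mu_i$ of $F$, $i\ge1$, satisfy $\prod_j\tilde\mu_{w_j}=t^{-m}(1+O(t))$ for every necklace $w$. Hence
\[
\tilde\mu_i=\omega t^{-1}\big(1+t\tilde\gamma_i+o(t)\big),\qquad \omega^m=1 .
\]
Let $\tilde p$ be the limiting configuration of the finite fixed points of $F$, with two points normalized to $0$ and $1$. Then $\tilde\gamma$ and $\tilde p$ are algebraic over $\bbQ(\gamma,p)$.

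There is a permutation $\pi$ of the necklaces such that $\lambda_w(f_t)=\lambda_{\pi w}(F)$. Let $n_i(w)$ denote the number of occurrences of the letter $i$ in $w$. Comparing the expansions as in \eqref{eq_first} gives
\begin{equation}\label{eq_match}
\sum_in_i(w)\gamma_i+\Theta_w(p)=\sum_in_i(\pi w)\tilde\gamma_i+\omega^{-1}\Theta_{\pi w}(\tilde p).
\end{equation}

If $w$ involves only the letters $i$ and $l$, and has $b$ blocks of $l$'s, then $\Theta_w=b\,\theta_{il}$. So the mean of $\ell_w$ over the necklaces with $m-k$ letters $i$ and $k$ letters $l$ is
\begin{equation}\label{eq_mean}
(m-k)\gamma_i+k\gamma_l+b_k\theta_{il},\qquad\text{where } b_1=b_{m-1}=1<b_2 .
\end{equation}
The three means with $k=1,2,m-1$ determine $\gamma_i,\gamma_l,\theta_{il}$ linearly. Thus the $\ell_w$ have transcendence degree $2d-2$, and by \eqref{eq_match} the pair $(\tilde\gamma,\tilde p)$ is also generic over $\bbQ$.

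\emph{Step 1: $\tilde p$ does not depend on $\gamma$.} Extend $\partial_j=\partial/\partial\gamma_j$ to the algebraic closure of $\bbQ(\gamma,p)$. It sends the left side of \eqref{eq_match} to an integer. Each $\omega^{-1}\theta_{il}(\tilde p)$ is a difference of two right sides, so $\omega^{-1}\partial_j\theta(\tilde p)$ is an integer vector $\mathbf v$. Since $\theta(\tilde p)$ is a generic point of $Y$, the ideal of $Y$ is stable under differentiation in the direction $\mathbf v$. By Lemma~\ref{lem_theta}(ii), $\mathbf v=0$. By Lemma~\ref{lem_theta}(i), $\partial_j\tilde p=0$.

\emph{Step 2: $\pi$ preserves the numbers of letters, after relabelling.} Applying $\partial_j$ to \eqref{eq_match} now gives
\[
n_j(w)=\sum_ic_in_i(\pi w),\qquad c_i=\partial_j\tilde\gamma_i .
\]
So the linear form $\sum c_in_i$ has the same distribution of values on necklaces as $n_j$. These values are integers in $[0,m-1]$. Necklaces in two letters show that $c_i-c_l\in\bbZ$ and $(m-2)|c_i-c_l|\le m-1$. Hence the form is a constant plus $\sum_{i\in I}n_i$, for a proper nonempty set $I$.

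If both $I$ and its complement had at least two elements, this sum would take both values $0$ and $m$, which is impossible. Comparing ranges, we find that the form is $n_i$ for some $i$, or that $d\ge3$ and the form is $m-1-n_i$. The latter has mean $m-1-m/d$, which differs from the mean $m/d$ of $n_j$. So, after relabelling the fixed points of $F$, we have $n_j(\pi w)=n_j(w)$ for all $j$ and $w$.

\emph{Step 3: conclusion.} By Step 2, \eqref{eq_match} and \eqref{eq_mean}, we have $\tilde\gamma=\gamma$ and $\theta(p)=\omega^{-1}\theta(\tilde p)$. The sum of the $\theta_{il}$ is a nonzero constant, so $\omega=1$. By Lemma~\ref{lem_theta}(i), we may normalize $F$ so that $\tilde p=p$. Thus $F$ is itself a map of the form $f_t$, with parameters $(\gamma(s),p(s))$ tending to $(\gamma,p)$.

For each pair of letters and each $k\in\{1,2,m-1\}$, take the mean of $(t^m\lambda_w-1)/t$ over the necklaces used in \eqref{eq_mean}. These means are holomorphic functions of $(t,\gamma,p)$ near $t=0$. At $t=0$ they define an immersion in $(\gamma,p)$, by \eqref{eq_mean} and Lemma~\ref{lem_theta}(i). So for all small $t$ they are injective on one fixed neighborhood of $(\gamma,p)$. By Step 2 they take the same values for $F$ and for $f_t$. Hence $F=f_t$.
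\end{proof}

\end{document}
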